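\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\MCSP}{\mathrm{MCSP}}

\title{Pseudorandom generators matching the shrinkage lower bounds\\ for De Morgan formulas and depth-two threshold circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct pseudorandom generators that match the shrinkage-based lower bounds for two circuit classes. For De Morgan formulas of size $s$ we obtain error $\eps$ with seed length $s^{1/3}\log^{2/3}(1/\eps)\cdot\polylog(s)\cdot\log n$. This removes the factor $2^{O(\sqrt{\log s})}$ from the best previous generator and meets the known size--correlation tradeoff up to polylogarithmic factors, for every $\eps$. It also shows that the Minimum Circuit Size Problem needs formulas of size $N^3/\polylog N$. For depth-two threshold circuits with arbitrary weights and $n^{5/2-\gamma}$ wires, and hence for those with $n^{3/2-\gamma}$ gates, we obtain seed length $n^{1-\Omega(\gamma)}$ and error $n^{-\Omega(\gamma)}$. These are the exponents of the Kane--Williams lower bound. Earlier generators for general circuits of this kind were limited to a subquadratic number of wires or a sublinear number of gates.

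Both results rest on new ways of applying shrinkage to many blocks of variables at once. For formulas, we share the cost of a pseudorandom restriction among the blocks, so that $O(\log\log s)$ rounds of shrinkage suffice. For threshold circuits, we introduce a random cutoff that turns shrinkage in expectation into simplification on every block.
\end{abstract}

\section{Introduction}

{\bf Shrinkage.} A circuit class shrinks if fixing most of the input bits at random reduces the size of its circuits by a predictable factor. Subbotovskaya \cite{Sub61} discovered this phenomenon for De Morgan formulas, and Andreev \cite{And87} combined it with a counting argument to obtain superquadratic lower bounds. H{\aa}stad \cite{Has98} and Tal \cite{Tal14} found the optimal shrinkage bound, which gives explicit functions of formula size $n^3/\polylog n$. Kane and Williams \cite{KW16} carried out the same plan for depth-two threshold circuits. They proved lower bounds of $n^{3/2}/\polylog n$ gates and $n^{5/2}/\polylog n$ wires.

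Impagliazzo, Meka, and Zuckerman \cite{IMZ19} showed that shrinkage also yields pseudorandom generators (PRGs). Split the variables into blocks. If the circuit restricted to any one block has a short description, then a single random string, slightly longer than that description, can supply the randomness for all the blocks. One would like this method to give a nontrivial PRG at every size for which shrinkage gives a lower bound. There have been two obstacles:
\begin{itemize}
\item[(i)] shrinkage under \emph{pseudorandom} restrictions is quantitatively weaker than shrinkage under truly random ones, and
\item[(ii)] a lower bound needs one good restriction, while a PRG needs a good restriction for \emph{every block}.
\end{itemize}

\paragraph{Shrinkage under pseudorandom restrictions.}
A round that keeps a $1/b$ fraction of the variables can be derandomized with $\poly(b)$-wise independence, and it shrinks a formula by a factor $b^2/A$ for a constant $A$. Earlier generators compose many rounds with small $b$. Roughly speaking, they pay $\poly(b)$ for the seed of a round and $A^{\log s/\log b}$ for the accumulated constants. The product is $2^{\Theta(\sqrt{\log s})}$ at best.

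\paragraph{Shrinkage in expectation.}
For threshold circuits, shrinkage with high probability is false. If all the bottom gates are small perturbations of majority, then they all survive a restriction together with probability $\Omega(n^{-1/2})$. A hybrid argument over nearly $n$ blocks cannot afford this.

\paragraph{Shared restrictions and random cutoffs.}
We deal with (i) by arranging the blocks in a tree. The randomness of a round is charged to all the blocks below it, which allows $b$ to grow doubly exponentially towards the root. Only $O(\log\log s)$ rounds are then needed, and the constants accumulate to $\polylog s$. We deal with (ii) by multiplying the circuit, in the analysis only, by a random test that rejects inputs on which many gates are close to their thresholds. The test is itself simple on every block, so the generator fools it too.

\section{PRGs for De Morgan formulas and depth-two threshold circuits}\label{sec:results}

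Suppose that an explicit PRG for a class has seed length below $n$ and error below $1/2$. Then its range is an $\mathsf{NP}$ language that the class cannot compute. The known lower bounds for $\mathsf{NP}$ are therefore the natural benchmark, and both of our generators reach it.

\subsection{PRGs for De Morgan formulas}

\begin{theorem}[PRG for De Morgan formulas]\label{thm:formula}
There is an absolute constant $c$ such that, for all $n,s\ge2$ and $\eps\in(0,1/2]$, there is an explicit $\eps$-PRG for $n$-variable De Morgan formulas of size $s$ with seed length
\[
O\big(s^{1/3}\cdot\log^{2/3}(1/\eps)\cdot\log^{c}s\cdot\log n\big).
\]
\end{theorem}

Thus error $2^{-r}$ is achieved with a nontrivial seed for formulas of size up to $n^3/(r^2\,\polylog n)$. The best known average-case lower bounds have the same tradeoff \cite{KRT17,Tal14}. For constant error, improving Theorem~\ref{thm:formula} by more than a polylogarithmic factor would improve the best formula lower bound known for $\mathsf{NP}$.

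Each output bit of the generator can be computed by a small circuit, and this has a consequence for the Minimum Circuit Size Problem. Let $\MCSP_\theta:\zo^N\to\zo$ accept the truth tables of the functions on $\log N$ bits that have circuits of size at most $\theta$.

\begin{corollary}\label{cor:mcsp}
There is an absolute constant $c'$ such that, for $\log N\le\theta\le N/\log^2N$, every De Morgan formula for $\MCSP_\theta$ has size $\Omega(\theta^3/\log^{c'}N)$. In particular, MCSP needs formulas of size $N^3/\polylog N$.
\end{corollary}

\subsubsection{Background and prior PRGs for formulas}

Formulas of size $s$ have approximate degree $O(\sqrt s)$ \cite{Rei11}, so they are fooled by $O(\sqrt s\log(1/\eps))$-wise independence. The exponent $1/3+o(1)$ was first obtained in \cite{IMZ19}, for polynomially small error. Hatami, Hoza, Tal, and Tell \cite{HHTT21} reduced the $s^{o(1)}$ factor and extended the result to exponentially small error. Cheraghchi, Kabanets, Lu, and Myrisiotis \cite{CKLM20} made the generator of \cite{IMZ19} locally computable. They deduced an $N^{3-o(1)}$ lower bound for MCSP, with a superpolylogarithmic loss. Table~\ref{tab:formula} compares the seed lengths.

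\begin{table}[h]
\centering\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|}\hline
Reference & Seed length\\\hline
Bounded independence, \cite{Rei11} & $O(\sqrt s\,\log(1/\eps)\log n)$\\\hline
\cite{IMZ19} & $s^{1/3}\cdot2^{O(\log^{2/3}s)}$ \ for $n,1/\eps\le\poly(s)$\\\hline
\cite{HHTT21} & $\big(s^{1/3}\log^{2/3}(1/\eps)+\log^2(1/\eps)\big)\cdot2^{O(\sqrt{\log s})}\cdot\polylog n$\\\hline\hline
{\bf This work} & $s^{1/3}\log^{2/3}(1/\eps)\cdot\polylog s\cdot\log n$\\\hline
\end{tabular}
\caption{PRGs with error $\eps$ for De Morgan formulas of size $s$.}\label{tab:formula}
\end{table}

\subsubsection{Our PRG and approach}

We start with a generator of logarithmic seed length for small formulas. We do not construct it explicitly. It is \emph{sampled}, using a part of the seed that is drawn once and reused throughout, as in \cite{NZ96,IMZ19}. We then enlarge the class that it fools in stages. A stage hashes the variables into $b$ blocks, fills each block with an independent output of the previous generator, and adds one bounded-independence string. The seed grows by a factor of about $b$, and the formula size by a factor of about $b^2$.

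A single stage is a partition-based form of the Ajtai--Wigderson construction \cite{AW85}; compare \cite{MZ13,Lyu22}. To keep the error small, we work with decision trees that have formulas at their leaves. Servedio and Tan \cite{ST19} used decision trees with simple leaves for this purpose in the Ajtai--Wigderson framework, and \cite{HHTT21} used them for formulas. Cutting a formula into small pieces and treating frequent variables separately are ideas from \cite{IMZ19}. What is new is the recursion, in which a stage may use a value of $b$ that is polynomial in the number of blocks below it.

\subsection{PRGs for depth-two threshold circuits}

A linear threshold function (LTF) has the form $\one[\sum_vw_vx_v\ge\theta]$, with arbitrary real weights. Our second generator handles a class somewhat larger than depth two.

\begin{definition}\label{def:class}
For $\gamma\in(0,1)$, let $\mathcal T(n,\gamma)$ be the class of functions $\varphi(T_1,\dots,T_a)$ on $\zo^n$ of the following form. The function $\varphi$ is an arbitrary Boolean function of $a\le n^{1-\gamma}$ bits. Each $T_j$ is an LTF of the inputs and of a common set of \emph{bottom gates}. The bottom gates are LTFs of the inputs, with at most $n^{5/2-\gamma}$ nonzero weights in total.
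\end{definition}

\begin{theorem}[PRG for depth-two threshold circuits]\label{thm:thr}
For every fixed $\gamma\in(0,1)$ and all large $n$, there is an explicit $n^{-\gamma/3}$-PRG for $\mathcal T(n,\gamma)$ with seed length at most $n^{1-\gamma/60}$. In particular, it fools depth-two threshold circuits with at most $n^{5/2-\gamma}$ wires, and those with at most $n^{3/2-\gamma}$ gates.
\end{theorem}

\paragraph{Background and prior PRGs for threshold circuits.}
Gopalan, O'Donnell, Wu, and Zuckerman \cite{GOWZ10} fool monotone functions of $m$ LTFs with a seed of length nearly linear in $m$. Servedio and Tan \cite{ST17} (see the account in \cite{HHTT21}) gave a PRG for depth-two circuits with a subquadratic number of wires. The generators of \cite{HHTT21} handle arbitrary functions of $n^{1-\Omega(1)}$ LTFs, and depth-$d$ circuits with $n^{1+2^{-O(d)}}$ wires.

Much shorter seeds are known for special top gates. These include AND \cite{OST22} and $k$-out-of-$m$ thresholds, for which Qin, Yao, Zhao, and Zhou \cite{QYZZ26} obtain seed length $\poly(k,\log m,1/\eps)\log n$. Chen, Tal, and Wang \cite{CTW26} go beyond \cite{KW16} for a function in $\mathsf{E}^{\mathsf{NP}}$, using a circuit-analysis algorithm in place of a PRG. Table~\ref{tab:thr} lists the generators that allow a general top gate.

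\begin{table}[h]
\centering\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|}\hline
Reference & Depth-two circuits fooled with seed length $n^{1-\Omega(1)}$\\\hline
\cite{ST17} & $n^{2-\gamma}$ wires\\\hline
\cite{HHTT21} & $n^{1-\gamma}$ gates\\\hline\hline
{\bf This work} & $n^{5/2-\gamma}$ wires, and hence $n^{3/2-\gamma}$ gates\\\hline
\end{tabular}
\caption{PRGs for depth-two threshold circuits with arbitrary weights.}\label{tab:thr}
\end{table}

\paragraph{Our PRG and approach.}
The generator fills the blocks of a random partition with independent outputs of one sampled generator. As in \cite{KW16}, the Littlewood--Offord lemma shows that few bottom gates are near their thresholds on average. We multiply the circuit by a random cutoff that discards the inputs where this fails. On the remaining inputs, fixing a constant number of variables in a block leaves few nontrivial gates, except with very small probability.

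That probability must also be small under pseudorandom inputs. Following an idea of Trevisan and Xue \cite{TX13}, we bound the failure event by a function that the generator fools. The resulting error is only polynomially small, like the correlation bound of \cite{KW16}. The generators of \cite{HHTT21} have exponentially small error for their smaller circuits.

\subsection{Organization}

Section~\ref{sec:shrink} recalls shrinkage for formulas, and Section~\ref{sec:pseudo} proves the pseudorandom version that we need. Section~\ref{sec:framework} gives the two building blocks of our generators. Section~\ref{sec:cutoff} develops the cutoff for threshold circuits. Theorems~\ref{thm:formula} and~\ref{thm:thr} are proved in Section~\ref{sec:final}, and Corollary~\ref{cor:mcsp} in Appendix~\ref{app:mcsp}.

\subsection{Preliminaries}

Logarithms are to base $2$, and $U$ denotes a uniform string. A map $G:\zo^\sigma\to\zo^n$ \emph{$\eps$-fools} $f$ if $|\E f(G(U))-\E f(U)|\le\eps$. It is an \emph{$\eps$-PRG} for a class if it $\eps$-fools every member. It is \emph{explicit} if it is computable in time $\poly(n,\sigma)$.

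Let $2\le b\le n$ be a power of two. A $k$-wise independent uniform map $[n]\to[b]$ can be sampled with $O(k\log n)$ bits, by evaluating a random polynomial of degree less than $k$ over a field of size $2^{\lceil\log n\rceil}$. The case $b=2$ gives $k$-wise independent strings.

A De Morgan formula is a binary tree of AND and OR gates with literals at its leaves. Its size is the number of leaves, and constants have size $0$. We write $L(f)$ for the least size of a formula for $f$. For $S\subseteq[n]$ and $x\in\zo^n$, the restriction $\rho(S,x)$ leaves the variables in $S$ free and fixes the others according to $x$. We write $f|_\rho$ for the restricted function.

A function $\mathrm{Ext}:\zo^K\times\zo^d\to\zo^m$ is a \emph{$(\kappa,\eta)$-extractor} if $\mathrm{Ext}(X,U)$ is within total variation distance $\eta$ of uniform whenever $X$ has min-entropy at least $\kappa$.

\begin{theorem}[\cite{GUV09}]\label{thm:guv}
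For all $\kappa\le K$ and $\eta>0$ there is an explicit $(\kappa,\eta)$-extractor with $d=O(\log(K/\eta))$ and $m\ge\kappa/2$.
\end{theorem}

\section{Shrinkage of De Morgan formulas}\label{sec:shrink}

A \emph{$p$-random restriction} is $\rho(S,x)$, where $S$ contains each coordinate independently with probability $p$, and $x$ is uniform and independent of $S$.

\begin{theorem}[\cite{Tal14}, sharpening \cite{Has98}]\label{thm:tal}
For every Boolean function $f$ and every $p\in(0,1)$, a $p$-random restriction $\rho$ satisfies $\E\,L(f|_\rho)=O\big(p^2L(f)+p\sqrt{L(f)}\big)$.
\end{theorem}

The constant in this bound is absolute. We apply the theorem only to small pieces of a formula. The following decomposition is a variant of those in \cite{IMZ19,Tal14}. We include a proof because we need to control the occurrences of each variable.

\begin{lemma}\label{lem:decomp}
Let $F$ be a formula of size at most $s$, and let $1\le\ell\le s$. There are formulas $g_1,\dots,g_M$, with $M\le7s/\ell$ and each of size at most $2\ell$, such that:
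\begin{enumerate}
\item $L(F|_\rho)\le\sum_iL(g_i|_\rho)$ for every restriction $\rho$;
\item each variable occurs in $g_1,\dots,g_M$ together at most twice as often as in $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a node \emph{large} if it has more than $\ell$ leaves below it. If the root is not large, take $g_1=F$. Otherwise, let the \emph{type} of a large node be its number of large children.

The subformulas at the nodes of type $0$ are disjoint and have size in $(\ell,2\ell]$. So there are at most $s/\ell$ of them, and we take each as a piece. There are fewer nodes of type $2$ than of type $0$. The nodes of type $1$ form maximal paths, each ending just above a different node of type $0$ or $2$. Hence there are at most $2s/\ell$ such paths.

Each node on a path has one child that is not large. Cut each path greedily into segments, closing a segment as soon as these children hold more than $\ell$ leaves in total. Each segment then holds at most $2\ell$ leaves, and there are at most $s/\ell+2s/\ell$ segments. A segment computes a function $g(x,y)$, where $y$ is the value of the large node just below it. This function is monotone in $y$, so
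\[
g(x,y)=g(x,0)\vee\big(y\wedge g(x,1)\big).
\]
Take $g(x,0)$ and $g(x,1)$ as pieces.

There are at most $7s/\ell$ pieces, and each leaf of $F$ appears in at most two of them. Finally, $F$ is computed from the pieces by an AND/OR formula that uses each piece once. This gives the first item.
\end{proof}

\section{A pseudorandom shrinkage lemma}\label{sec:pseudo}

Let $\C(h,s)$ be the class of functions on $\zo^n$ computed by a decision tree of depth at most $h$ whose leaves are labeled by formulas of size at most $s$. The parameters need not be integers. The class is closed under replacing $f(x)$ by $f(x\oplus z)$.

Call a random pair $(S,x)$ \emph{$(k,p)$-independent} if, for every $I\subseteq[n]$ with $|I|\le k$, the pair $(S\cap I,x_I)$ is distributed as it is for a $p$-random restriction.

\begin{theorem}[Pseudorandom shrinkage]\label{thm:pseudo}
There is an absolute constant $A\ge1$ with the following property. Let $b\ge2$, $r\ge1$ and $h\ge b^6r$ be integers, and let $f\in\C(h,s)$. To every restriction $\rho$ one can assign functions
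\[
f^-_\rho,\ f^+_\rho\ \in\ \C(16h/b,\ As/b^2)
\]
of the free variables, with $f^-_\rho\le f|_\rho\le f^+_\rho$, such that the following holds. If $(S,x)$ is $(3h,1/b)$-independent and $\rho=\rho(S,x)$, then
\[
\Pr\big[f^-_\rho(x)\ne f^+_\rho(x)\big]\le2^{1-r}.
\]
\end{theorem}

Note that the depth of the tree shrinks along with the formulas. This is what allows the theorem to be iterated with varying values of $b$.

\subsection{Formulas with no frequent variable}

\begin{lemma}\label{lem:light}
There is an absolute constant $A\ge 1$ such that the following holds for integers $b\ge2$ and $r\ge1$. Let $F$ be a formula of size at most $s$ in which each variable occurs at most $s/(b^6r)$ times. If $(S,x)$ is $(2b^2r,1/b)$-independent and $\rho=\rho(S,x)$, then
\[
\Pr\big[L(F|_\rho)>As/b^2\big]\le2^{-r}.
\]
\end{lemma}

\begin{proof}
If $s<b^6r$, then $F$ is constant. Otherwise apply Lemma~\ref{lem:decomp} with $\ell=b^2$. Let $V_i$ be the set of variables of $g_i$, and put $Z_i=L(g_i|_\rho)$ and $Z=\sum_iZ_i$. Both $|V_i|$ and $Z_i$ are at most $2b^2$.

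A product of $r$ of the $Z_i$ depends on at most $2b^2r$ coordinates. So in bounding $\E Z^r$ we may assume that $\rho$ is a truly $(1/b)$-random restriction. Theorem~\ref{thm:tal} then gives $\E Z_i\le c_0$ for an absolute constant $c_0$.

Each variable lies in at most $2s/(b^6r)$ of the sets $V_j$. Hence, for $a<r$, a union $V_{i_1}\cup\dots\cup V_{i_a}$ meets at most $4s/b^4$ of these sets. For every other $j$, the variable $Z_j$ is independent of $Z_{i_1}\cdots Z_{i_a}$. It follows that
\[
\E[Z_{i_1}\cdots Z_{i_a}Z]\le\E[Z_{i_1}\cdots Z_{i_a}]\Big(c_0\cdot\frac{7s}{b^2}+\frac{4s}{b^4}\cdot2b^2\Big).
\]
Summing over $i_1,\dots,i_a$ and using induction, we get $\E Z^r\le((7c_0+8)s/b^2)^r$. Since $L(F|_\rho)\le Z$, Markov's inequality proves the lemma with $A=2(7c_0+8)$.
\end{proof}

\subsection{Putting the pieces together: Proof of Theorem~\ref{thm:pseudo}}

Write $h'=16h/b$ and $s'=As/b^2$. Take a tree for $f$ in which no path repeats a variable and no leaf formula contains a variable queried above it. At each leaf, query all variables that occur more than $s/(b^6r)$ times in the formula, and substitute the answers. There are at most $b^6r\le h$ such variables, so the resulting tree $T$ has depth at most $2h$.

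For a leaf $\lambda$ of $T$, let $J_\lambda$ be the set of variables queried on the way to $\lambda$, and let $F_\lambda$ be its formula. Then $F_\lambda$ contains no variable of $J_\lambda$, and it satisfies the hypothesis of Lemma~\ref{lem:light}.

Given $\rho$, restrict $T$ by $\rho$. Replace each internal node at depth $\lfloor h'\rfloor$ of the restricted tree by a leaf labeled ``?''. Also relabel by ``?'' each remaining leaf $\lambda$ with $L(F_\lambda|_\rho)>s'$. Define $f^-_\rho$ by reading ``?'' as $0$, and $f^+_\rho$ by reading it as $1$. Both functions lie in $\C(h',s')$, and $f^-_\rho\le f|_\rho\le f^+_\rho$.

Now let $\rho=\rho(S,x)$. If the two functions differ at $x$, then the leaf $\lambda$ that $x$ reaches in $T$ satisfies
\[
|J_\lambda\cap S|>h'\qquad\text{or}\qquad L(F_\lambda|_\rho)>s'.
\]
Fix $\lambda$ and condition on $x$ reaching it. This is a condition on $x_{J_\lambda}$ only, and $|J_\lambda|\le2h$. So $S\cap J_\lambda$ is still a truly random subset of $J_\lambda$ of density $1/b$. With $j=\lfloor h'\rfloor+1\ge r$, the first event has conditional probability at most
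\[
\binom{2h}{j}b^{-j}\le\Big(\frac{2eh}{bj}\Big)^j\le2^{-j}\le2^{-r}.
\]
Outside $J_\lambda$, the conditioned pair is $(h,1/b)$-independent, and $h\ge2b^2r$. By Lemma~\ref{lem:light}, the second event has conditional probability at most $2^{-r}$. Averaging over $\lambda$ completes the proof.\qed

\section{Applying shrinkage: a framework for PRG constructions}\label{sec:framework}

\paragraph{A sampled generator.}
Any small family of functions is fooled by a random generator with a very short seed. The standard connection between extractors and samplers \cite{NZ96,Zuc97} lets us sample such a generator cheaply.

\begin{lemma}\label{lem:sample}
For all integers $m,D\ge1$ and $\eta\in(0,1/2]$, there is an explicit map $E:\zo^K\times\zo^d\to\zo^m$ with
\[
K=O(m+D+\log(1/\eta)),\qquad d=O(\log(K/\eta)),
\]
that has the following property. For every family $\F$ of at most $2^D$ Boolean functions on $\zo^m$, the generator $E(X,\cdot)$ $\eta$-fools all of $\F$ for all but an $\eta$ fraction of $X\in\zo^K$.
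\end{lemma}

\begin{proof}
Put $\kappa=2m+D+\lceil\log(2/\eta)\rceil$ and $K=2\kappa$. Let $E$ be the extractor of Theorem~\ref{thm:guv}, truncated to $m$ bits. For $f\in\F$, fewer than $2^\kappa$ strings $X$ satisfy $\E f(E(X,U))>\E f(U)+\eta$. Otherwise the uniform distribution on these strings would violate the extractor property. The same holds for deviations downwards. The fraction of exceptional $X$ is therefore at most $2^{D+1+\kappa-K}\le\eta$.
\end{proof}

We call $X$ \emph{good} for $\F$ if $E(X,\cdot)$ $\eta$-fools all of $\F$.

\paragraph{One stage of the formula generator.}
Let $G':\zo^\sigma\to\zo^n$ be a generator, and let $2\le b\le n$ be a power of two. Draw, independently, a $3h$-wise independent map $\pi:[n]\to[b]$, a $3h$-wise independent string $z\in\zo^n$, and uniform seeds $y_1,\dots,y_b\in\zo^\sigma$. Define a new generator $G$ whose $v$th output bit is
\begin{equation}\label{eq:stage}
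z_v\oplus G'(y_{\pi(v)})_v .
\end{equation}
Its seed length is $b\sigma+O(h\log n)$.

\begin{lemma}\label{lem:stage}
Let $r\ge1$ and $h\ge b^6r$ be integers. If $G'$ is an $\eps$-PRG for $\C(16h/b,As/b^2)$, then $G$ fools $\C(h,s)$ with error $b(\eps+2^{1-r})$.
\end{lemma}

\begin{proof}
Fix $f\in\C(h,s)$. Let $x^{(i)}$ be obtained from \eqref{eq:stage} by replacing $G'(y_1),\dots,G'(y_i)$ with independent uniform strings. Then $x^{(0)}$ is the output of $G$, and $x^{(b)}$ is uniform.

Fix $i\in[b]$ and put $S=\pi^{-1}(i)$. The string $z$ is independent of all the other random choices, so $(S,x^{(i)})$ is $(3h,1/b)$-independent. Condition on $\pi$, on $z$, and on the $b-1$ strings used for the other blocks. This determines
\[
\rho=\rho(S,x^{(i-1)})=\rho(S,x^{(i)}).
\]
On $S$, the string $x^{(i-1)}$ is a fixed shift of an output of $G'$, while $x^{(i)}$ is uniform. The generator $G'$ $\eps$-fools every shift of the functions $f^\pm_\rho$ of Theorem~\ref{thm:pseudo}. Since $f^-_\rho\le f|_\rho\le f^+_\rho$, under this conditioning we have
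\[
\big|\E f(x^{(i-1)})-\E f(x^{(i)})\big|\le\eps+\Pr\big[f^-_\rho(x^{(i)})\ne f^+_\rho(x^{(i)})\big].
\]
By Theorem~\ref{thm:pseudo}, the last term averages to at most $2^{1-r}$. Summing over $i$ proves the lemma.
\end{proof}

\section{Simplification lemmas for depth-two threshold circuits}\label{sec:cutoff}

Throughout this section $\gamma\in(0,1)$ is fixed, $n$ is large in terms of $\gamma$, and $C=\varphi(T_1,\dots,T_a)\in\mathcal T(n,\gamma)$. Write each bottom gate as
\[
g(x)=\one[\ell_g(x)\ge0],\qquad\ell_g(x)=\sum_{v\in V_g}w_{g,v}x_v-\theta_g,
\]
where all the $w_{g,v}$ are nonzero. Constant gates can be absorbed into the $T_j$. So we may assume that each $V_g$ is nonempty, and there are at most $n^{5/2}$ bottom gates. Set
\[
b=\lfloor n^{\gamma/50}\rfloor,\qquad c=\lceil10/\gamma\rceil,\qquad\Lambda=n^{1-\gamma/4},\qquad k=\lceil\sqrt n\,\rceil,\qquad q=n^{-7/2+\gamma/2}.
\]
Let $t$ be the least power of two with $t\ge n/b$. Note that $t\le n$.

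After adding unused coordinates, we identify the coordinate set with $[b]\times\mathbb Z_t$. For independent uniform shifts $\tau=(\tau_1,\dots,\tau_b)\in\mathbb Z_t^b$, define the blocks
\[
B_i=\{(j,\,i+\tau_j):j\in[b]\},\qquad i=1,\dots,t.
\]
They partition the coordinates into sets of size $b$. For each $i$, any $2c$ distinct coordinates all lie in $B_i$ with probability at most $t^{-2c}$. We identify $\zo^{B_i}$ with $\zo^b$.

We use two classical facts.

\begin{fact}[Littlewood--Offord, in the form of Erd\H{o}s \cite{Erd45}]\label{fact:lo}
Suppose that at least $j\ge1$ of the numbers $w_v$ have absolute value at least $\omega>0$, and let $x\in\zo^n$ be uniform. Then $\sum_vw_vx_v$ lies in any given half-open interval of length $\omega$ with probability at most $1/\sqrt j$.
\end{fact}

\begin{fact}[following Chow \cite{Cho61}]\label{fact:chow}
Fix $\psi:\zo^b\to\mathbb R$. As $\alpha$ ranges over the affine functions on $\zo^b$, there are at most $(2^b+1)^{b+1}=2^{O(b^2)}$ distinct functions $\one[\psi+\alpha\ge0]$.
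\end{fact}

\begin{proof}
We show that such a function $f$ is determined by the $b+1$ integers $\sum_yf(y)$ and $\sum_yf(y)y_v$, $v\in[b]$. Suppose that $f$ and $f'$, given by $\alpha$ and $\alpha'$, have the same integers. Then
\[
\sum_y(f-f')(y)\,(\psi+\alpha)(y)=\sum_y(f-f')(y)\,(\psi+\alpha')(y).
\]
The terms on the left are nonnegative and those on the right are nonpositive, so all of them vanish. A point where $f\ne f'$ would give a nonzero term on one of the two sides.
\end{proof}

\subsection{Near-ties and a random cutoff}

For $u\in V_g$, define the \emph{near-tie indicator}
\[
N_{g,u}(x)=\one\big[\,|\ell_g(x)|\le b\,|w_{g,u}|\,\big].
\]
It is the AND of two LTFs. A \emph{triple} is $(g,u,v)$ with $u,v\in V_g$ and $u\ne v$. There are at most $n^{7/2-\gamma}$ triples. For distinct coordinates $u,v$, put
\[
\lambda_{uv}(x)=\sum_{g:\ u,v\in V_g}N_{g,u}(x),\qquad\lambda(x)=\sum_{u\ne v}\lambda_{uv}(x).
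\]

Make $k$ independent draws. Each draw returns any given triple with probability $q$, and returns nothing with the remaining probability. This is possible because $qn^{7/2-\gamma}\le1$. The \emph{cutoff} is the random Boolean function
\[
\Phi(x)=\prod_{(g,u,v)\text{ drawn}}\big(1-N_{g,u}(x)\big).
\]

\begin{lemma}\label{lem:cutoff}
The cutoff has the following two properties.
\begin{enumerate}
\item $\Pr_{\Phi,U}[\Phi(U)=0]\le12\,b\,n^{-\gamma/2}$.
\item For every $x$, \ $\E_\Phi[\Phi(x)]\cdot\lambda(x)^c\le c!\,n^{(3-\gamma/2)c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the weights of $g$ by decreasing absolute value, and let $w_{g,u}$ be the $j$th. The interval defining $N_{g,u}$ is covered by $2b+1\le3b$ half-open intervals of length $|w_{g,u}|$. Fact~\ref{fact:lo} gives $\E N_{g,u}(U)\le3b/\sqrt j$. Therefore
\[
\E\lambda(U)\le\sum_g|V_g|\sum_{j\le n}\frac{3b}{\sqrt j}\le6\,b\,n^{3-\gamma}.
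\]
For every $x$ we have $\E_\Phi\Phi(x)=(1-q\lambda(x))^k$. Also $n^{-3+\gamma/2}\le kq\le2n^{-3+\gamma/2}$. The first item follows from $1-(1-q\lambda)^k\le kq\lambda$. The second follows from $(1-q\lambda)^k\lambda^c\le e^{-kq\lambda}\lambda^c\le c!\,(kq)^{-c}$.
\end{proof}

\subsection{Simplification on a block}

A \emph{face} is a subcube of $\zo^b$ obtained by fixing at most $2c$ coordinates. Since $c\gamma\le11$, the number of faces is at most $(2b+1)^{2c}=O_\gamma(n^{0.44})\le\sqrt n$. Fix an order on the faces.

Fix a block $B_i$ and an assignment to the coordinates outside it. Call a bottom gate \emph{nontrivial} on a face $P$ if its restriction to $P$ depends on at least two variables. Call $P$ \emph{tame} for the assignment if at most $b^2\Lambda$ gates are nontrivial on it.

Let $K_{i,P}(x)$ indicate that $P$ is the first face that contains $x_{B_i}$ and is tame for the rest of $x$. Let $K_{i,\bot}(x)$ indicate that there is no such face. Thus
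\begin{equation}\label{eq:partition}
K_{i,\bot}+\sum_PK_{i,P}=1.
\end{equation}
We bound $K_{i,\bot}$ by a polynomial of constant degree in the near-tie indicators, namely
\[
\Psi_i(x)=\sum_{\substack{u_1,v_1,\dots,u_c,v_c\in B_i\\ \text{all distinct}}}\ \prod_{j=1}^c\frac{\lambda_{u_jv_j}(x)}{\Lambda}.
\]

\begin{lemma}\label{lem:tame}
For every $i$ and $x$, we have $K_{i,\bot}(x)\le\Psi_i(x)$ and $\E_{\Phi,\tau}[\Phi(x)\Psi_i(x)]\le c!\,n^{-2.1}$. Here $\Phi$ and $\tau$ are independent.
\end{lemma}

\begin{proof}
For the first claim, suppose that $\Psi_i(x)<1$. Form a graph on $B_i$ by joining $u$ and $v$ when $\lambda_{uv}(x)\ge\Lambda$ or $\lambda_{vu}(x)\ge\Lambda$. A matching with $c$ edges would contribute at least $1$ to $\Psi_i(x)$. So a maximal matching covers fewer than $2c$ vertices. Let $P$ be the face through $x_{B_i}$ that fixes these vertices. No two free coordinates of $P$ are adjacent.

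Let $g$ be nontrivial on $P$. Suppose that $N_{g,u}(x)=0$ for every free $u\in V_g$. Then $|\ell_g(x)|$ exceeds the sum of the absolute values of the at most $b$ free weights, and $g$ is constant on $P$, a contradiction. So $N_{g,u}(x)=1$ for some free $u\in V_g$.

Since $g$ is nontrivial, $V_g$ contains another free coordinate $v$. Thus $g$ is counted by $\lambda_{uv}(x)$, which is less than $\Lambda$. There are at most $b^2$ pairs $(u,v)$, so $P$ is tame and $K_{i,\bot}(x)=0$.

For the second claim, the choice of blocks gives $\E_\tau\Psi_i(x)\le(\lambda(x)/(t^2\Lambda))^c$. By Lemma~\ref{lem:cutoff} and $t\ge n/b$,
\[
\E_{\Phi,\tau}[\Phi(x)\Psi_i(x)]\le c!\Big(\frac{n^{3-\gamma/2}}{t^2\Lambda}\Big)^c\le c!\,\big(b^2n^{-\gamma/4}\big)^c\le c!\,n^{-0.21\gamma c}\le c!\,n^{-2.1}.\qedhere
\]
\end{proof}

\subsection{Counting the restricted functions}

Fix $C$, $\Phi$ and $\tau$. Let $\F(C,\Phi,\tau)$ be the family of functions on $\zo^b$ obtained as follows. Choose a block $B_i$, fix the coordinates outside it arbitrarily, and restrict one of these functions:
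\begin{itemize}
\item[(a)] $\Phi$ times a product of at most $c$ near-tie indicators;
\item[(b)] $\Phi\,K_{i,\bot}$;
\item[(c)] $\Phi\,K_{i,P}\,C$, for a face $P$.
\end{itemize}

\begin{lemma}\label{lem:count}
$|\F(C,\Phi,\tau)|\le2^D$, where $D=\lceil n^{1-\gamma/10}\rceil$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:chow} with $\psi=0$, a restricted bottom gate or near-tie indicator is specified by $O(b^2)$ bits. So the restriction of $\Phi$, or of any function of type (a), is specified by $O(b^2k)=O(n^{0.54})$ bits. The set of tame faces is specified by $\sqrt n$ bits. It determines the restrictions of $K_{i,\bot}$ and of every $K_{i,P}$, so type (b) is covered as well.

For type (c), the function is zero unless $P$ is tame. In that case it remains to specify $P$ and the restriction of $C$ to $P$. List the gates that are nontrivial on $P$, together with their restrictions to $P$. This takes
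\[
b^2\Lambda\cdot O(\log n+b^2)=O(n^{1-0.17\gamma})
\]
bits.

Every other bottom gate depends on at most one variable of $P$, and so it is affine on $P$. Hence each $T_j$ restricts to $\one[\psi_j+\alpha_j\ge0]$, where $\alpha_j$ is affine and $\psi_j$ is the weighted sum of the listed gates. The function $\psi_j$ is determined by the list and by $C$. By Fact~\ref{fact:chow}, another $O(b^2)$ bits specify the restriction of $T_j$. This is $O(b^2n^{1-\gamma})$ bits over all $j$, and the top function $\varphi$ is fixed. For large $n$, the total is less than $D$.
\end{proof}

\section{PRGs for formulas and threshold circuits from the simplification lemmas}\label{sec:final}

\subsection{PRGs for De Morgan formulas}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
We may assume that $s<n^3$, since otherwise the identity map will do. Let $r=\lceil\log(6s/\eps)\rceil$. If $s<8r$, use an $s$-wise independent string, whose seed length is $O(s\log n)=O(s^{1/3}r^{2/3}\log n)$. Otherwise let $t\ge2$ be the power of two with
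\[
t\le(s/r)^{1/3}<2t.
\]

\medskip\noindent{\bf The schedule.}
Put $a_0=60$, and define
\[
\beta_j=\min\Big\{\lfloor a_j/6\rfloor,\ \log t-\sum_{i<j}\beta_i\Big\},\qquad a_{j+1}=a_j+\beta_j-4.
\]
Stop at the first $J$ for which $\sum_{j<J}\beta_j=\log t$. For $j\le J-2$ we have $\beta_j=\lfloor a_j/6\rfloor$. By induction, $a_{j+1}\ge\frac76a_j-5\ge\frac{13}{12}a_j\ge60$ for these $j$. Since every $a_j$ is at most $60+\log t$, it follows that
\[
J=O(1+\log\log t).
\]
Set
\[
b_j=2^{\beta_j},\qquad h_j=2^{a_j}r,\qquad t_j=\prod_{i<j}b_i,\qquad s_J=s,\qquad s_j=As_{j+1}/b_j^2 .
\]
Then $t_J=t$, $s_0=A^Js/t^2$ and $h_j=h_0t_j/16^j$. For $j<J$ we have $5\beta_j\le a_j-4$, and therefore
\begin{equation}\label{eq:schedule}
h_j=16h_{j+1}/b_j\qquad\text{and}\qquad h_{j+1}\ge b_j^6\,r .
\end{equation}

\medskip\noindent{\bf The base generator.}
Let $u=\lceil s_0\rceil+h_0$. Let $\Gamma:\zo^m\to\zo^n$ generate a $u$-wise independent string, with $m=O(u\log n)$. There are $2^{O(u\log n)}$ formulas $F$ of size at most $u$, and $\Gamma$ fools each of them with no error.

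Apply Lemma~\ref{lem:sample} to the family of all these functions $F\circ\Gamma$, with $\eta=2^{-h_0-r}$. As $h_0=O(r)$ and $\log u=O(r)$, we obtain a map $E$ with $K=O(u\log n)$ and $d=O(r\log n)$. For $X\in\zo^K$, define
\[
G_0^X(y)=\Gamma(E(X,y)).
\]
Every function in $\C(h_0,s_0)$ is a sum of at most $2^{h_0}$ formulas of size at most $u$, one for each leaf of its tree. So for good $X$, the generator $G_0^X$ fools $\C(h_0,s_0)$ with error $\eps_0=2^{h_0}\eta=2^{-r}$. Its seed length is $\sigma_0=d$.

\medskip\noindent{\bf The stages.}
Obtain $G_{j+1}^X$ from $G_j^X$ by \eqref{eq:stage}, with $b=b_j$ and $h=h_{j+1}$. Here $b_j\le t\le n$. The same $X$ is used everywhere. By \eqref{eq:schedule} and Lemma~\ref{lem:stage}, for good $X$ the generator $G_j^X$ fools $\C(h_j,s_j)$ with error $\eps_j$ and seed length $\sigma_j$, where
\[
\eps_{j+1}=b_j(\eps_j+2^{1-r}),\qquad\sigma_{j+1}=b_j\sigma_j+O(h_{j+1}\log n).
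\]
Dividing by $t_{j+1}$ and summing over $j$ gives
\[
\frac{\eps_J}{t}=2^{-r}+2^{1-r}\sum_{j<J}\frac1{t_j}\le5\cdot2^{-r},\qquad
\frac{\sigma_J}{t}=\sigma_0+\sum_{j<J}O\Big(\frac{h_0\log n}{16^{j+1}}\Big)=O(r\log n).
\]

\medskip\noindent{\bf The overall generator.}
Draw $X$ uniformly and run $G_J^X$ on a uniform seed. Formulas of size $s$ belong to $\C(h_J,s_J)$, so they are fooled with error at most $\eps_J+\eta\le6t\,2^{-r}\le\eps$. The seed length is
\[
K+\sigma_J=O\big((A^Js/t^2+tr)\log n\big)=O\big(A^Js^{1/3}r^{2/3}\log n\big).
\]
Now $A^J=O(\log^{O(1)}s)$ and $r=O(\log s\cdot\log(1/\eps))$, which gives the stated bound. Computing one output bit takes one recursive call per stage, so the generator is explicit.
\end{proof}

\subsection{PRGs for depth-two threshold circuits}

\begin{proof}[Proof of Theorem~\ref{thm:thr}]
We keep the notation of Section~\ref{sec:cutoff}. Take $E$ from Lemma~\ref{lem:sample}, with
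\[
m=b,\qquad D=\lceil n^{1-\gamma/10}\rceil,\qquad\eta=n^{-4c-3}.
\]
The seed consists of the shifts $\tau$, a string $X\in\zo^K$, and strings $y_1,\dots,y_t\in\zo^d$. The generator writes $E(X,y_i)$ on the block $B_i$, for each $i$. It is explicit, and its seed length is
\[
b\log t+O(D)+t\cdot O_\gamma(\log n)=O_\gamma(n^{1-\gamma/50}\log n)\le n^{1-\gamma/60}.
\]

Fix $C\in\mathcal T(n,\gamma)$, and draw its cutoff $\Phi$ independently of the seed. Condition on $\Phi$ and $\tau$. By Lemmas~\ref{lem:sample} and~\ref{lem:count}, $X$ is good for $\F(C,\Phi,\tau)$ except with probability $\eta$. Fix a good $X$. The blocks of the output are now independent.

Let $H_i$ be the hybrid in which $B_1,\dots,B_i$ are uniform and the other blocks are filled by the generator. Thus $H_0$ is the output and $H_t=U$. If every restriction of a function to $B_i$ lies in $\F(C,\Phi,\tau)$, then its expectations under $H_{i-1}$ and $H_i$ differ by at most $\eta$.

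\medskip\noindent{\bf Fooling the failure event.}
A function of type (a) has this property for every block. So its expectation under any hybrid is within $t\eta$ of its expectation under $U$. In particular this holds for $\Phi$.

Expanding the $\lambda_{uv}$ expresses $\Phi\Psi_i$ as a sum of at most $n^{4c}$ functions of type (a), each with coefficient $\Lambda^{-c}\le1$. Together with Lemma~\ref{lem:tame}, this gives
\begin{equation}\label{eq:failure}
\E[(\Phi K_{i,\bot})(H_i)]\le\E[(\Phi\Psi_i)(H_i)]\le\E[(\Phi\Psi_i)(U)]+n^{4c}t\eta .
\end{equation}

\medskip\noindent{\bf One hybrid step.}
By \eqref{eq:partition},
\[
\Phi C=\sum_P\Phi K_{i,P}C+\Phi K_{i,\bot}C .
\]
Between $H_{i-1}$ and $H_i$, the expectation of each of the at most $\sqrt n$ terms in the sum changes by at most $\eta$. The last term lies between $0$ and $\Phi K_{i,\bot}$, which is of type (b). So both of its expectations lie in the interval $[0,\ \E[(\Phi K_{i,\bot})(H_i)]+\eta]$. Using \eqref{eq:failure}, we get
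\[
\big|\E(\Phi C)(H_{i-1})-\E(\Phi C)(H_i)\big|\le\E[(\Phi\Psi_i)(U)]+(\sqrt n+1+n^{4c}t)\,\eta .
\]
Since $t\le n$, the second terms sum over $i$ to at most $2/n$.

\medskip\noindent{\bf Removing the cutoff.}
The expectations of $(1-\Phi)C$ under $H_0$ and under $U$ both lie in $[0,\ \Pr[\Phi(U)=0]+t\eta]$. Hence
\[
\big|\E C(H_0)-\E C(U)\big|\le\Pr_U[\Phi(U)=0]+\sum_{i=1}^t\E_U[(\Phi\Psi_i)(U)]+\frac3n .
\]
Add $\eta$ for the strings $X$ that are not good, and average over $\Phi$ and $\tau$. By Lemmas~\ref{lem:cutoff} and~\ref{lem:tame}, the error of the generator is at most
\[
12\,b\,n^{-\gamma/2}+t\cdot c!\,n^{-2.1}+\frac4n\le n^{-\gamma/3}
\]
for large $n$.

Finally, a depth-two circuit with at most $n^{5/2-\gamma}$ wires lies in $\mathcal T(n,\gamma)$, with $a=1$. A circuit with at most $n^{3/2-\gamma}$ gates has at most $n^{5/2-\gamma}$ wires into its bottom gates, so it lies in the class as well.
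\end{proof}

\appendix
\section{Proof of Corollary~\ref{cor:mcsp}}\label{app:mcsp}

We follow the local-PRG method of \cite{CKLM20}, and we use their near-linear-size implementation of the extractor of \cite{NZ96}.

\begin{lemma}[\cite{CKLM20}]\label{lem:cklm}
For $\eta>0$ there is a $(K/2,\eta)$-extractor $\zo^K\times\zo^d\to\zo^m$, with $m=\Omega(K)$ and $d=\polylog(K/\eta)$, that is computed by a circuit of size $K\cdot\polylog(K/\eta)$.
\end{lemma}

Let $N$ be large, and let $2\le s<N^3$. Run the construction of Theorem~\ref{thm:formula} with $n=N$ and $\eps=1/3$. Then $r=O(\log N)$ and $\eta\ge1/\poly(N)$.

In the proof of Lemma~\ref{lem:sample}, use Lemma~\ref{lem:cklm} in place of Theorem~\ref{thm:guv}, increasing $K$ by a constant factor if necessary. The error analysis is unchanged. We now have $\sigma_0=\polylog N$, so $K$, $u$, and all the $h_j$ and $\sigma_j$ are at most $s^{1/3}\,\polylog N$.

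Consider computing the $v$th output bit from the seed and from $v\in\zo^{\log N}$.
\begin{itemize}
\item At stage $j$ we evaluate two polynomials with $3h_{j+1}$ coefficients at $v$, to obtain $\pi(v)$ and $z_v$. We then select one of the $b_j$ seeds for the stage below. With Horner's rule and a multiplexer, this takes $(h_{j+1}+\sigma_{j+1})\,\polylog N$ gates.
\item At the base we run the extractor once and evaluate one polynomial with $u$ coefficients. This takes $(K+u)\,\polylog N$ gates.
\end{itemize}
In the case $s<8r$, the whole computation is a single polynomial evaluation. There are $O(\log\log N)$ stages. After fixing the seed, we conclude that every output of the generator is the truth table of a circuit of size $s^{1/3}\,\polylog N$.

Take $s=\lfloor\theta^3/\log^{c'}N\rfloor$, with $c'$ large enough that this circuit size is at most $\theta$. If $s<2$, the corollary holds because $\MCSP_\theta$ is not constant. Otherwise $\MCSP_\theta$ accepts every output of the generator. It accepts a uniform string with probability at most $2^{O(\theta\log\theta)-N}=o(1)$. So it is not $1/3$-fooled, and therefore $L(\MCSP_\theta)>s$.\qed

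\end{document}
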